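\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\otilde}{\widetilde{O}}
\newcommand{\hit}{\operatorname{hit}}
\newcommand{\vin}{\operatorname{in}}
\newcommand{\vout}{\operatorname{out}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\E}{\mathbf{E}}

\title{Testing subdivision-freeness:\\ Certificates with prescribed path lengths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study one-sided error testers for properties of bounded degree graphs that are defined by forbidden subdivisions. The paths of a subdivision may be required to have given lengths modulo an integer or, more generally, given values in a finite group. We prove that every property defined by finitely many such patterns can be tested with $\otilde(\sqrt n)$ queries. This is optimal up to logarithmic factors, already for cycle-freeness. The theorem covers $H$-subdivision-freeness and odd-$H$-minor-freeness for every $H$, every immersion-closed property, and the absence of cycles with length in any given residue class. Unlike proper minor-closed properties, these can hold in expanders, and to our knowledge no general sublinear one-sided tester was known for any of the four families. Bipartiteness, cycle-freeness and minor-freeness are special cases. The queries do not depend on the pattern: one random subgraph of size $\otilde(\sqrt n)$ is likely to contain any fixed pattern that cannot be removed cheaply from the input.
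\end{abstract}

\section{Introduction}

A property tester reads a small part of its input and distinguishes inputs that have a property from inputs that are far from it. We work in the bounded degree model of Goldreich and Ron~\cite{GR02}. The input is a simple graph $G=(V,E)$ with $n$ vertices and degrees at most a constant $d$, and a query returns the $i$th neighbor of a vertex. The graph is \emph{$\eps$-far} from a property if more than $\eps dn$ edges must be changed to obtain it. A \emph{one-sided} tester always accepts a graph with the property, and rejects an $\eps$-far graph with probability at least $2/3$. To reject, it must have seen a certificate that the property fails.

Two lines of work find such certificates with about $\sqrt n$ queries. The first concerns parity. Goldreich and Ron~\cite{GR99} find an odd cycle in a graph that is far from bipartite, and Fei and Rubinfeld~\cite{FR26} recently sharpened their analysis. The second concerns topology. Seshadhri~\cite{S09} finds a cycle in a graph that is far from a forest, matching the $\Omega(\sqrt n)$ lower bound of~\cite{GR02} up to logarithmic factors. That paper points out how few properties were understood beyond constant query complexity. Following a conjecture of Benjamini, Schramm and Shapira~\cite{BSS08}, it asks for extensions to other minors. After progress on special minors~\cite{CGRSSS,FLVW}, Kumar, Seshadhri and Stolman~\cite{KSS18} found every fixed minor with $n^{1/2+o(1)}$ queries. In a different direction, Yoshida~\cite{Y26} gives sublinear one-sided testers for bounded width constraint satisfaction problems. These include bipartiteness, but do not express disjointness of paths.

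Much less is known about the other containment relations of structural graph theory. Kawarabayashi and Yoshida~\cite{KY13} test $K_t$-subdivision-freeness with a constant number of queries, but with two-sided error. We know of no earlier one-sided tester with $o(n)$ queries for excluding a $K_5$-subdivision, an odd $K_4$-minor, or a cycle of length $1$ modulo $3$.

\subsection{Subdivision-freeness}

We prove one theorem for all of these problems. Fix a finite group $\Gamma$. In a \emph{labelled graph}, every ordered pair of adjacent vertices has a label $g(u,v)\in\Gamma$. No relation between $g(u,v)$ and $g(v,u)$ is assumed, and both are revealed when the edge is queried. The \emph{value} $g(Q)$ of a directed path $Q$ is the product of its labels, in order. An ordinary graph is labelled by taking $\Gamma=\mathbb{Z}_k$ and $g\equiv1$, so that the value of a path is its length modulo $k$.

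A \emph{pattern} is a finite simple graph $H$ without isolated vertices, in which every edge $e$ has an orientation and an element $\gamma_e\in\Gamma$, and is declared \emph{rigid} or \emph{flexible}. A \emph{copy} of $H$ is a subdivision of $H$ in $G$ in which the path of each edge $e$ has value $\gamma_e$, and the path of each rigid edge is a single edge. Let $\hit_H(G)$ be the least number of vertices that meet all copies.

\begin{theorem}\label{thm-main}
There is a randomized procedure, depending only on $n$ and $d$, that makes $O(\sqrt n\log^{13}n)$ queries and has the following guarantee. Fix a finite group $\Gamma$, a pattern $H$ and $\eps>0$. If $\hit_H(G)\ge\eps n$, then with probability $1-o(1)$ the queried edges contain a copy of $H$ with $O(\log^{20}n)$ vertices.

Consequently, for every finite family of patterns, the property of containing no copy of any of them has a one-sided tester with $O(\sqrt n\log^{13}n)$ queries.
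\end{theorem}

\begin{corollary}\label{cor-main}
For fixed $d$ and $\eps$, each of the following properties of ordinary graphs has a one-sided tester with $O(\sqrt n\log^{13}n)$ queries.
\begin{enumerate}
\item Containing no subdivision of a fixed graph $H$. More generally, containing no subdivision in which the path of each edge $e$ has length in a given eventually periodic set $S_e$.
\item Containing no cycle whose length is $j$ modulo $k$, for fixed $j$ and $k$.
\item Containing no odd $H$-minor, for a fixed graph $H$.
\item Any property closed under (weak) immersions, or under minors.
\end{enumerate}
\end{corollary}

The exponent $1/2$ in the theorem cannot be lowered, since cycle-freeness is a special case. For minors, the theorem replaces the factor $n^{o(1)}$ in the query bound of~\cite{KSS18} by a polylogarithm. Its main content lies in the other properties.

These need a different argument. A tester for a minor can succeed as soon as it meets an expander, because expanders contain all fixed minors. But a cubic expander has no $K_5$-subdivision, and a bipartite expander has no odd $K_4$-minor. Here expansion does not even imply that a certificate exists. Moreover, when walks intersect near their starting point, one can contract them to build a minor. Contraction is not available for subdivisions, and it would destroy path lengths. Our proof instead takes a copy that exists in $G$, which the tester may have no chance of finding. It cuts this copy into bounded pieces, and rebuilds it from other pieces of the same types. The main combinatorial step shows that the values of the long paths can always be restored.

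The theorem counts queries, and our dependence on $\eps$ is not polynomial. For the trivial group, the queried subgraph can be checked in time $n^{1/2+o(1)}$: the proof leaves $n^{o(1)}$ candidates for the branch vertices, and the disjoint paths problem is solvable in almost linear time~\cite{KPS24}. We make no claim about the running time for general groups. It would be interesting to know which induced patterns can be found with $\otilde(\sqrt n)$ queries. Odd holes, which would give a tester for perfect graphs, are a natural first case.

\section{Preliminaries and intuition}

Throughout, $d$, $\eps\in(0,1)$, $\Gamma$ and $H$ are fixed, hidden constants may depend on them, and $n$ is large. Until the proof of Theorem~\ref{thm-main} we assume that $H$ is connected. We write $m=|E(H)|$, and $\hit(D)$ for $\hit_H(G[D])$. The subpath of a path $Q$ from $u$ to $v$ is $Q[u,v]$, and its part from $u$ onwards is $Q[u,\cdot]$.

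A random walk moves to each neighbor with probability $1/(2d)$ and otherwise stays where it is. Its transition matrix $P$ is symmetric, hence doubly stochastic. Let $p_u^t=P^t(u,\cdot)$. All walks are performed in $G$. We use the parameters
\[
L=\lceil\ln n\rceil,\quad \ell_1=L^2,\quad \ell_2=L^4,\quad \ell_3=L^6,\quad \ell=\ell_1+\ell_2+\ell_3,\quad M=L^{20}.
\]
The analysis also uses the constants
\begin{gather*}
\alpha=\eps/10,\qquad C=\lceil512d^2/\alpha^2\rceil,\qquad a=\lfloor2/\alpha\rfloor+1,\\
R_0=(C+1)a,\qquad R_{i+1}=20CmR_i,\qquad r=R_{m+1}.
\end{gather*}

For $Y\subseteq U\subseteq V$, let $N(Y)$ be the set of neighbors of $Y$ in $U\setminus Y$. Call $U$ \emph{expanding} if $|N(Y)|\ge\alpha|Y|$ whenever $|Y|\le M$. Integrating over level sets then gives, for every $f:U\to[0,\infty)$ supported on at most $M$ vertices,
\begin{equation}\label{eq-coarea}
\alpha\sum_{u\in U}f(u)\le\sum_{uv\in E(G[U])}|f(u)-f(v)|.
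\end{equation}
For $v\in U$, let $B(v)$ be the ball of radius $r$ around $v$ in $G[U]$. It has $O(1)$ vertices.

A \emph{probe} is a random walk of length $\ell_1+\ell_2$. Its \emph{head} consists of its first $\ell_1$ steps. Consider the last time at which the probe is at a vertex of its head; this time is at least $\ell_1$. The vertex occupied then is the \emph{terminal} of the probe, and the walk from that time on is its \emph{exit}. The \emph{stem} is a fixed path inside the head from the starting vertex to the terminal. Thus the exit meets the head only at the terminal.

Here is the idea of the proof. If the copies of $H$ lie in small pieces of $G$, a local search finds one. Otherwise there are many copies in an expanding set. We sample some balls there and send probes out of each. Walks from the ends of two probes have similar distributions, so $O(\sqrt n)$ of them produce a collision. This joins the two terminals by a path, and the paths obtained for different pairs are almost always disjoint. In effect, we can wire the terminals together as we please.

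We do not control the values of these wires. To correct them, we make detours that enter a ball at one terminal and leave it at another. The common values of such detours generate a subgroup $A$ of $\Gamma$. After deleting few vertices, every detour has its value in $A$. We show that this forces the value of any long path to be determined, up to an element of $A$, by its two ends. Hence a bounded number of detours can imitate each long path of a true copy.

\section{Inside a well-connected set}\label{sec-well}

Fix an expanding set $U$ and a probability distribution $q$ on $V$. Consider a probe that starts at $y$, is at $x$ after $\ell_1$ steps, and ends at $z$. Call it \emph{regular} if
\begin{equation}\label{eq-regular}
P^{\ell_1}(y,x)\le2/M,\qquad P^{\ell_2}(x,z)\le2/M,\qquad \|p_z^{\ell_3}-q\|_1\le3/10.
\end{equation}

\begin{definition}\label{def-well}
A set $D\subseteq U$ is \emph{well connected with source $s$} if $|D|\ge L^{17}$ and every $v\in D$ satisfies the following conditions.
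\begin{enumerate}
\item $P^{\ell_1}(s,v)\ge\eps/(4L^2|D|)$.
\item For every $y\in B(v)$, a probe from $y$ is regular with probability at least $7/8$.
\end{enumerate}
\end{definition}

This section proves the following lemma.

\begin{lemma}\label{lem-well}
Let $D$ be well connected with source $s$, and let $\hit(D)\ge\eps|D|/4$. With probability $\Omega(1)$, the edges queried by {\sc Pattern Finder} on input $s$ contain a copy of $H$ with $O(L^6)$ vertices.
\end{lemma}

\begin{center}
\fbox{\begin{minipage}{0.93\columnwidth}
{\sc Pattern Finder}\\
{\bf Input:} Vertex $s$
\begin{enumerate}
\item Run $L^3$ walks of length $\ell_1$ from $s$, and call their endpoints \emph{roots}.
\item For every vertex within distance $\lfloor\log_{d+1}L\rfloor$ of a root, query all its edges and run $L^2$ probes from it.
\item From the end of each probe, run a \emph{batch} of $\lceil10\sqrt n\rceil$ walks of length $\ell_3$.
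\end{enumerate}
\end{minipage}}
\end{center}

There are at most $L^4$ vertices in Step~2, so the procedure makes $O(\sqrt nL^{12})$ queries. For the analysis, we sample $L^2$ independent probes from every vertex in advance. The procedure reveals only those that it needs.

\subsection{The graph around a vertex}

We first show that a few vertices cannot block the probes from a larger set.

\begin{claim}\label{clm-escape}
Let $S\subseteq V$ with $|S|\le L$. For all but at most $C|S|$ vertices $y\in U$, a walk of length $\ell_1$ from $y$ avoids $S$ with probability at least $1/4$.
\end{claim}

\begin{proof}
Let $\zeta=1-1/\ell_1$ and $f(y)=\E[\zeta^\sigma]$, where $\sigma$ is the time at which a walk from $y$ first hits $S$. Then $f=1$ on $S$ and $f=\zeta Pf$ elsewhere. Therefore
\[
\frac{\|f\|_2^2}{\ell_1}+\frac{\zeta}{2d}\sum_{uv\in E}(f(u)-f(v))^2=\langle f,(I-\zeta P)f\rangle\le|S|.
\]
Let $\psi$ be the restriction of $\max(f-1/8,0)$ to $U$. Its support has at most $64\ell_1|S|\le M$ vertices. Apply \eqref{eq-coarea} to $\psi^2$ and use Cauchy--Schwarz:
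\[
\alpha\|\psi\|_2^2\le\sum_{uv\in E(G[U])}|\psi(u)-\psi(v)|\,(\psi(u)+\psi(v))\le\sqrt{4d|S|}\cdot\sqrt{2d}\,\|\psi\|_2 .
\]
So at most $64\|\psi\|_2^2\le C|S|$ vertices of $U$ have $f\ge1/4$. From any other $y\in U$, we have $\Pr[\sigma\le\ell_1]\le f(y)\zeta^{-\ell_1}\le3/4$.
\end{proof}

\begin{definition}\label{def-good}
A vertex $v\in D$ is \emph{good} if the sampled probes satisfy the following conditions.
\begin{enumerate}
\item From time $\ell_1$ on, each regular probe from $B(v)$ avoids all other probes from $B(v)$. In particular, it avoids $B(v)$.
\item For every $J\subseteq B(v)$, the union of the stems of the regular probes from $J$ contains $\lceil|J|/C\rceil$ disjoint paths from $J$ to terminals of these probes.
\end{enumerate}
\end{definition}

\begin{claim}\label{clm-good}
With probability $1-o(1)$, all but at most $\eps|D|/16$ vertices of $D$ are good.
\end{claim}

\begin{proof}
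By Markov's inequality, it suffices to show that a fixed $v\in D$ is good with probability $1-o(1)$. The probability that a probe is regular and is at a given vertex at a given time $t\ge\ell_1$ is at most $2/M$. This follows from the first inequality in \eqref{eq-regular}, because $P$ is doubly stochastic. The probes from $B(v)$ have $O(L^6)$ steps in total, so the first condition fails with probability $O(L^{12}/M)$.

Now let $J\subseteq B(v)$ and $S\subseteq V$ satisfy $C|S|<|J|$. By Claim~\ref{clm-escape}, there is $y\in J$ from which a probe is regular and has a head avoiding $S$ with probability at least $1/4-1/8$. With probability at least $1-(7/8)^{L^2}$, one of the sampled probes does this. There are $n^{O(1)}$ pairs $(J,S)$. So with probability $1-o(1)$, no such $S$ separates $J$ from the terminals in the union of the stems. Menger's theorem gives the second condition.
\end{proof}

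For each set $J$ that has the paths in the second condition, fix one family $\cP_J$ of them. For a good vertex $v$, define
\[
Z_v=G[B(v)]\cup\bigcup_{J\subseteq B(v)}\cP_J .
\]
The \emph{terminals of $Z_v$} are the far ends of these paths. There are $O(1)$ of them, and $Z_v$ has $O(L^4)$ vertices. By the first condition, each terminal has degree one in $Z_v$ and belongs to exactly one probe from $B(v)$. We identify it with that probe. Since the paths in $\cP_J$ are disjoint, we have the following fact.

\begin{quote}
$(*)$ If $J\subseteq B(v)$ is connected, $J\cap S=\emptyset$ and $|J|>C|S|$, then every vertex of $J$ is joined to a terminal by a path in $G[J]\cup\cP_J$ that avoids $S$.
\end{quote}

A \emph{link} is a directed path in $Z_v$ between two distinct terminals. Every component of $G[U]$ has more than $M$ vertices, so $|B(v)|>r>C$, and $Z_v$ contains a link. A \emph{leg} from a nonterminal vertex $u$ is a path from $u$ to a terminal. Two legs from $u$ are \emph{compatible} if they share only $u$. A \emph{tripod} at $u$ consists of three pairwise compatible legs.

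A \emph{pocket} is a connected set $Y\subseteq U$ with $|Y|\le M$ and $|N(Y)|\le2$. By expansion, a pocket has at most $2/\alpha<a$ vertices. A \emph{junction} is a vertex of $U$ that lies in no pocket.

\begin{claim}\label{clm-junction}
Every path with $a$ vertices in $G[U]$ contains a junction. If $v$ is good and $u$ is a junction within distance $r-2C$ of $v$ in $G[U]$, then $Z_v$ contains a tripod at $u$.
\end{claim}

\begin{proof}
If the first vertex of the path is not a junction, let $Y$ be a maximal pocket containing it. The path leaves $Y$, so it contains some $u\in N(Y)$. Suppose that $u$ lies in a pocket $Y'$. If $N(Y')$ misses $Y$, then the connected set $Y\cup\{u\}$ lies in $Y'$. Otherwise
\[
N(Y\cup Y')\subseteq(N(Y)\setminus\{u\})\cup(N(Y')\setminus Y)
\]
has at most two vertices, and $Y\cup Y'$ is a pocket. Both cases contradict maximality, so $u$ is a junction.

For the second part, let $S$ be any set of at most two vertices other than $u$. The component of $u$ in $G[U]-S$ is not a pocket, so it has more than $M$ vertices. It contains a connected set $J\ni u$ of size $2C+1$, and $J\subseteq B(v)$. By $(*)$, the set $S$ does not separate $u$ from the terminals. Menger's theorem gives a tripod.
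\end{proof}

\subsection{Values of paths}

Suppose that every terminal $W$ is given two elements $\vin(W),\vout(W)\in\Gamma$. The \emph{weight} of a directed path is its value, multiplied on the left by $\vin(W)$ if it starts at a terminal $W$, and on the right by $\vout(W')$ if it ends at a terminal $W'$. For a leg $\lambda$, we write $\vout(\lambda)$ for its weight and $\vin(\lambda)$ for the weight of its reverse.

The next lemma passes from disjoint legs to arbitrary legs. It is in the spirit of known results on $3$-connected group-labelled graphs in which all cycles have value zero; see Thomas and Yoo~\cite{TY23}.

\begin{lemma}\label{lem-coset}
Let $A$ be a subgroup of $\Gamma$ containing the weight of every link in $Z_v$. If $Z_v$ has a tripod at $u$, then there is a left coset $\phi$ of $A$ such that every leg $\lambda$ from $u$ in $Z_v$ satisfies
\[
\vout(\lambda)A=\vin(\lambda)^{-1}A=\phi .
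\]
\end{lemma}

\begin{proof}
Two compatible legs $\lambda,\mu$ form a link in either direction. Hence $\vout(\lambda)A=\vin(\mu)^{-1}A$ and $\vout(\mu)A=\vin(\lambda)^{-1}A$. For a tripod $T_1,T_2,T_3$, these equations make all six cosets equal. Call their common value $\phi$, and call a leg \emph{correct} if both of its cosets equal $\phi$. A leg compatible with a correct leg is correct.

\emph{Step 1: compatible legs are correct.} Otherwise, choose a compatible pair $\lambda,\mu$ of incorrect legs with the fewest edges outside the tripod. No $T_i$ is compatible with $\lambda$, so $T_i$ has a first vertex $x_i\ne u$ in $\lambda\cup\mu$. Two of these three vertices lie on the same leg, say $x_1$ before $x_2$ on $\lambda$. Replace $\lambda[u,x_2]$ by $T_2[u,x_2]$. The new leg is compatible with $\mu$, and so is incorrect. The discarded path $\lambda[x_1,x_2]$ joins two branches of the tripod without using $u$, so it has an edge outside the tripod. This contradicts minimality.

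\emph{Step 2: all legs are correct.} We use induction on the length of the leg $\lambda$, simultaneously for all vertices that have a tripod. Choose compatible legs $\mu,\nu$ from $u$ so that the common initial segment of $\mu$ and $\lambda$ is as long as possible. Let it end at $x$. If $\lambda$ does not meet $\mu\cup\nu$ after $x$, then $\lambda$ is compatible with $\nu$ and we are done. Otherwise, let $x'$ be the first vertex of $\lambda$ after $x$ that lies in $\mu\cup\nu$.

If $x'\in\mu$, then $\lambda[u,x']\mu[x',\cdot]$ is compatible with $\nu$. If $x'\in\nu$ and $x=u$, then $\lambda[u,x']\nu[x',\cdot]$ is compatible with $\mu$. Either case contradicts the choice of the pair. So $x\ne u$ and $x'\in\nu$, and
\[
\mu[x,\cdot]\qquad\text{and}\qquad\lambda[x,x']\nu[x',\cdot]
\]
are compatible legs from $x$. Suppose that at most two vertices other than $x$ separate $x$ from the terminals. There must be one on each of these legs, so neither lies on $\mu[u,x]$. They then separate $u$ from the terminals, which is impossible. Thus $x$ has a tripod.

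Now $\mu[x,\cdot]$ is correct at $x$ by Step~1, and $\lambda[x,\cdot]$ is correct at $x$ by induction. Since $\lambda$ and $\mu$ agree up to $x$, they have the same two cosets. By Step~1, $\mu$ is correct, and hence so is $\lambda$.
\end{proof}

Our elements $\vin(W)$ and $\vout(W)$ will come from collisions between batches. We need a birthday paradox in which the colliding walks are not biased towards any particular vertices. The selection rule below is used only in the analysis.

\begin{claim}\label{clm-collide}
Let $z,z'$ be the ends of two regular probes. From each, independently run a Poisson number of walks of length $\ell_3$, with mean $4\sqrt n$. There is a randomized rule that, with probability at least $1/10$, selects one walk from each side with a common endpoint, and otherwise selects nothing. On each side, the probability that any given walk is selected is at most its probability as an ordinary random walk.
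\end{claim}

\begin{proof}
Let $w(x)=\min(p_z^{\ell_3}(x),p_{z'}^{\ell_3}(x))$. By \eqref{eq-regular}, $\sum_xw(x)\ge0.7$. Consider only the vertices with $w(x)\ge1/(10n)$, which contribute at least $0.6$ to this sum. The numbers of walks ending at different vertices are independent. Both sides have a walk ending at $x$ with probability at least
\[
\bigl(1-e^{-4\sqrt n\,w(x)}\bigr)^2\ge\tfrac14\min\bigl(1,16n\,w(x)^2\bigr)\ge w(x)/4 .
\]
When this happens, toss an independent coin so that $x$ is \emph{marked} with overall probability exactly $w(x)/4$. If exactly one vertex is marked, select the first walk on each side that ends there.

The probability that $x$ is the only marked vertex is between $3w(x)/16$ and $w(x)/4$. So the rule succeeds with probability at least $0.6\cdot3/16>1/10$. Given $x$, the selected walk from $z$ is a random walk conditioned to end at $x$. As $w(x)\le p_z^{\ell_3}(x)$, the last assertion follows for $z$, and likewise for $z'$.
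\end{proof}

A batch can supply this Poisson number of walks, except with probability $o(1)$. For regular probes $W,W'$, follow the exit of $W$, then the two selected walks, and then the exit of $W'$ backwards. Erasing loops gives a path from the terminal of $W$ to the terminal of $W'$, which we call a \emph{route}. Fix an element $c(W,W')\in\Gamma$ such that, with probability at least $1/(10|\Gamma|)$, the rule succeeds and the route has value $c(W,W')$. This element depends on the two probes, but not on their batches.

\subsection{Analysis}

Fix probes that satisfy the conclusion of Claim~\ref{clm-good}. For every good vertex $h$, fix a link in $Z_h$. Let it run from the terminal $h^-$ to the terminal $h^+$, and let $g_h$ be its value. We think of $h$ as a \emph{hub}, and set
\[
\vout_h(W)=c(W,h^-)\,g_h,\qquad\vin_h(W)=c(h^+,W).
\]
Thus $\vout_h(W)\vin_h(W')$ is the value that we expect when we travel from $W$ to $W'$ through the hub.

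Let $F$ be a set of flexible edges of $H$, and let $H'$ be a component of $H-F$, possibly a single vertex. A \emph{fragment} for $(F,H')$ in $Z_v$ is a copy of $H'$ in $Z_v$ together with some further paths. For each end in $H'$ of an edge $e\in F$, there is one path between the corresponding branch vertex and a terminal, directed as $e$ is. These paths meet each other and the copy of $H'$ only at their branch vertices, and they use distinct terminals. Put $K=|V(H)|+m|\Gamma|$.

\begin{definition}\label{def-plan}
A \emph{plan} for a tuple $(v_1,\dots,v_K)$ of good vertices consists of the following data.
\begin{enumerate}
\item A set $F$ of flexible edges, a fragment for each component of $H-F$, and a sequence of fewer than $|\Gamma|$ links for each $e\in F$. Each of these pieces has its own index $i$ and lies in $Z_{v_i}$.
\item An element of $\Gamma$ for each \emph{gap}. To define the gaps of $e\in F$, list the fragment path at the start of $e$, the links of $e$, and the fragment path at the end of $e$. A gap is a pair $(W,W')$, where one path in the list ends at $W$ and the next starts at $W'$.
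\end{enumerate}
For every $e\in F$, the product of the path values and gap elements, in order, must be $\gamma_e$. A good vertex $h$ \emph{fits} the plan if the element of every gap $(W,W')$ equals $\vout_h(W)\vin_h(W')$.
\end{definition}

A plan has at most $K$ gaps. If $h$ fits it, we would expect a copy of $H$ if only the hub could be used more than once.

\begin{lemma}\label{lem-plan}
There is a constant $\beta>0$ such that, for every good $h$, at least a $\beta^K$ fraction of the tuples in $D^K$ have a plan that $h$ fits.
\end{lemma}

\begin{proof}
Compute all weights using $\vin_h$ and $\vout_h$. The \emph{type} of a link is its weight. The type of a fragment consists of $F$, $H'$ and the weights of its paths to and from terminals. Let $N_0=O(1)$ be the number of possible types, and put $\beta=\eps/(16N_0)$. A type is \emph{common} if it occurs in $Z_v$ for at least $\beta|D|$ good vertices $v$. A good vertex $v$ is \emph{clean} if every type occurring in $Z_v$ is common.

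At most $\eps|D|/16+N_0\beta|D|=\eps|D|/8$ vertices of $D$ are not clean. Hence there is a copy of $H$ all of whose vertices are clean. Let $Q_e$ be its path for the edge $e$. Let $A$ be the subgroup generated by the common link types, so that Lemma~\ref{lem-coset} applies to $Z_v$ for every clean $v$.

For a clean junction $u$, let $\lambda_u$ be the single path in $\cP_{\{u\}}$, and put $\phi(u)=\vout(\lambda_u)A$. This leg lies in $Z_v$ whenever $u\in B(v)$. By Claim~\ref{clm-junction} and Lemma~\ref{lem-coset}, if $v$ is clean and within distance $r-2C$ of $u$ in $G[U]$, then
\begin{equation}\label{eq-phi}
\vout(\lambda)A=\vin(\lambda)^{-1}A=\phi(u)\qquad\text{for every leg $\lambda$ from $u$ in $Z_v$.}
\end{equation}

\emph{Cutting the copy.} One of the $m+1$ intervals $(R_i,R_{i+1}]$, $0\le i\le m$, contains the length of no $Q_e$. Fix this $i$, and let $F$ be the set of edges whose paths are longer than $R_{i+1}$. They are all flexible. For $e\in F$, write $Q_e=(u_0,\dots,u_k)$. By Claim~\ref{clm-junction}, we may choose junctions
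\[
b_e\in\{u_1,\dots,u_a\},\qquad b'_e\in\{u_{k-R_0+1},\dots,u_{k-Ca}\}.
\]
Call them \emph{ports}, and call $Q_e[u_0,b_e]$ and $Q_e[b'_e,u_k]$ \emph{stubs}.

\emph{Following a long path.} Let $u,u'$ be consecutive junctions on $Q_e[b_e,b'_e]$. The set $S$ of vertices of $Q_e[u,u']$ other than $u'$ has size at most $a$. Let $J$ consist of $u'$ and the next $Ca$ vertices of $Q_e$. Then $J\subseteq B(u)\cap B(u')$. By $(*)$, there is a leg $\lambda$ from $u'$ that avoids $S$ and lies in both $Z_u$ and $Z_{u'}$. So $Q_e[u,u']\lambda$ is a leg from $u$ in $Z_u$, and \eqref{eq-phi} gives $\phi(u)=g(Q_e[u,u'])\,\phi(u')$. Combining these identities along the path, we obtain
\begin{equation}\label{eq-transport}
\phi(b_e)=g(Q_e[b_e,b'_e])\,\phi(b'_e).
\end{equation}

\emph{Building fragments.} Fix a component $H'$ of $H-F$, and let $v$ be one of its branch vertices. Let $Y$ be the vertex set of the copy of $H'$ and of the stubs attached to it. This set is connected, $|Y|\le5mR_i$, and it contains $t\le2m$ ports. For each of these ports, take the $7CmR_i+1$ vertices next to it on its long path, on the side away from its stub. By the choice of $R_{i+1}$, these $t$ stretches are disjoint from each other and from $Y$. All of these vertices are within distance $12CmR_i+1\le r-2C$ of $v$.

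We claim that $Z_v$ has $t$ disjoint paths from the ports to terminals that meet $Y$ only at their starts. Otherwise, delete the vertices of $Y$ that are not ports. By Menger's theorem, a set $S$ of fewer than $t$ vertices then separates the ports from the terminals. Some port and its stretch both avoid $S$. The stretch has more than $C|S\cup Y|$ vertices, so $(*)$ joins it to a terminal avoiding $S\cup Y$. This is a contradiction.

These legs extend the stubs, and give a fragment for $(F,H')$ in $Z_v$. Its type is common because $v$ is clean. Do this for every component $H'$.

\emph{Restoring the values.} For $e\in F$, let $\lambda$ and $\lambda'$ be the legs just found at $b_e$ and $b'_e$. By \eqref{eq-phi} and \eqref{eq-transport},
\[
g(Q_e[b_e,b'_e])\in\vout(\lambda)\,A\,\vin(\lambda').
\]
Multiplying by the values of the two stubs gives $\gamma_e\in x_eAy_e$, where $x_e$ and $y_e$ are the weights of the fragment paths at the start and at the end of $e$. Every element of a finite group $A$ is a product of fewer than $|A|$ members of any generating set: take a shortest directed path in the Cayley graph. Hence $\gamma_e=x_ew_1\cdots w_jy_e$ for some common link types $w_1,\dots,w_j$ with $j<|\Gamma|$.

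We now have a list of at most $K$ common types, counted with repetition. Suppose that $v_1,\dots,v_K$ are good, and that for each $j$ the $j$th type in the list occurs in $Z_{v_j}$. Giving each gap the element $\vout_h(W)\vin_h(W')$ produces a plan that $h$ fits. There are at least $\beta|D|$ choices for each $v_j$.
\end{proof}

It remains to give each gap its own hub, and to check that the routes are disjoint.

\begin{proof}[Proof of Lemma~\ref{lem-well}]
Keep a root $v\in D$ with probability $\eps/(4L^2|D|\,P^{\ell_1}(s,v))$, and discard all roots outside $D$. Each of the $L^3$ roots is kept with probability $\eps/(4L^2)$, and the kept roots are independent and uniform in $D$. So, except with probability $o(1)$, the roots include $2K$ independent uniform vertices $v_1,\dots,v_K,h_1,\dots,h_K$ of $D$. They are independent of the probes. For large $n$, the procedure explores their balls, together with the probes from these balls and their batches.

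\emph{Many hubs fit one plan.} Condition on probes that satisfy Claim~\ref{clm-good}. Whether $h$ fits a plan depends only on the list of its gaps and their elements. Each $Z_v$ has $O(1)$ terminals, so a tuple $\mathbf v=(v_1,\dots,v_K)$ has at most $N_1=O(1)$ such lists. Choose a plan for $\mathbf v$ that is fitted by the largest fraction $\pi(\mathbf v)$ of $D$. Put $\pi(\mathbf v)=0$ if there is no plan. At least half of $D$ is good, so Lemma~\ref{lem-plan} gives $\E[\pi(\mathbf v)]\ge\beta^K/(2N_1)$. By Jensen's inequality, all of $h_1,\dots,h_K$ fit the chosen plan with probability
\[
\E[\pi(\mathbf v)^K]\ge\bigl(\beta^K/(2N_1)\bigr)^K=\Omega(1).
\]
The $2K$ balls are pairwise disjoint except with probability $O(1/|D|)$.

Suppose that both events occur. For the $j$th gap $(W,W')$, ask for a route from $W$ to $h_j^-$ and a route from $h_j^+$ to $W'$. Each probe is used at most once, so these requests use independent batches. With probability at least $(10|\Gamma|)^{-2K}$, all of them succeed and have the values given by $c$. Thus, with overall probability $\Omega(1)$, every gap is filled by two routes and a hub link whose combined value is the element of that gap.

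\emph{The pieces are disjoint.} Remove the conditioning. First imagine that every probe from the $2K$ balls has an independent \emph{continuation}, which is an ordinary walk of length $\ell_3$ from its end. Consider two kinds of meetings.
\begin{enumerate}
\item[(i)] A probe or continuation from one ball meets a probe or continuation from another ball.
\item[(ii)] The continuation of a regular probe meets the head of that probe, or meets another probe or continuation from the same ball.
\end{enumerate}
For distinct starting vertices $y,y'$, the expected number of meetings between their continued probes is $L^4\sum_{t,t'\le\ell}P^{t+t'}(y,y')$. A fixed $y'$ lies in a given random ball with probability $O(1/|D|)$. Summing over $y'$ and over the $O(1)$ vertices $y$ of another ball, the expected number of meetings of kind (i) with disjoint balls is $O(L^4\ell^2/|D|)=o(1)$.

For kind (ii), condition on the head of a probe and on all other probes and continuations. By the second inequality in \eqref{eq-regular}, the probability that the probe is regular and its continuation is at a given vertex at a given time is at most $2/M$. The expected number of these meetings is therefore $O(L^4\ell^2/M)=o(1)$.

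Now use the selected walks as the continuations of the probes in the routes, and discard all other continuations. Ignore meetings between the two selected walks of the same route. Every other meeting involves at most two selected walks, from different routes. Given the probes and roots, different routes are independent. By Claim~\ref{clm-collide}, each such meeting is thus no more likely than it was for ordinary continuations. So the probability that any of them occurs is $o(1)$.

With probability $\Omega(1)$, then, all gaps are filled and none of these meetings occurs. The $2K$ graphs $Z_{v_i},Z_{h_j}$ are then pairwise disjoint. Recall that an exit meets its own head only at its terminal, and that it avoids the other probes from a good ball. Hence the routes are pairwise disjoint and meet these graphs only at their ends. The fragments, links, hub links and routes form a subdivision of $H$, and by Definition~\ref{def-plan} all its paths have the required values. It consists of $O(1)$ pieces with $O(L^6)$ vertices each.
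\end{proof}

\section{The general case}

We now reduce an arbitrary graph to the setting of Section~\ref{sec-well}. The main tool is the standard entropy method for random walks, which goes back to Kaimanovich and Vershik~\cite{KV83}; see also~\cite{BDKY15}. We include the short proof.

\begin{lemma}\label{lem-entropy}
For all positive integers $t$ and $b$,
\[
\sum_{u,v}P^t(u,v)\,\|p_v^b-p_u^{t+b}\|_1\le n\sqrt{2tL/b}.
\]
In particular, $\sum_{uv\in E}\|p_u^b-p_v^b\|_1=o(n)$ for $b\ge L^2$.
\end{lemma}

\begin{proof}
Let $X_0,X_1,\dots$ be a walk from a uniform vertex, and let $\mathsf H_j$ be the entropy of $X_j$ given $X_0$. The increment $\mathsf H_{j+1}-\mathsf H_j$ equals the mutual information $I(X_1;X_{j+1}\mid X_0)$, which is nonincreasing in $j$ by the data processing inequality. Since $\mathsf H_0=0$ and $\mathsf H_b\le L$, we get $\mathsf H_{t+b}-\mathsf H_b\le tL/b$. This difference equals
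\[
\frac1n\sum_{u,v}P^t(u,v)\,\mathrm{KL}(p_v^b\,\|\,p_u^{t+b}).
\]
The inequalities of Pinsker and Jensen give the first assertion. For the second, take $t=1$ and compare both $p_u^b$ and $p_v^b$ with $p_u^{b+1}$, using $P(u,u)\ge1/2$ and $P(u,v)=1/(2d)$.
\end{proof}

The next lemma plays the part that the decomposition of~\cite{GR99} plays in~\cite{S09}. Its proof uses correlated sampling, as in Kleinberg and Tardos~\cite{KT02}.

\begin{lemma}\label{lem-source}
Let $U$ be expanding, with $\hit(U)\ge\eps n/2$. For at least $\eps n/5$ vertices $s$, there are a distribution $q$ and a set $D\subseteq U$ such that $D$ is well connected with source $s$ and $\hit(D)\ge\eps|D|/4$.
\end{lemma}

\begin{proof}
For a distribution $p$, let $\eta(p)=\sum_x\max(p(x)-1/M,0)$. The entries of $p$ larger than $2/M$ have total mass at most $2\eta(p)$. For fixed $x$, the function $y\mapsto\max(P^b(y,x)-1/M,0)$ is supported on at most $M$ vertices. Apply \eqref{eq-coarea} to it, sum over $x$, and use Lemma~\ref{lem-entropy}. This gives
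\begin{equation}\label{eq-light}
\sum_{y\in U}\eta(p_y^b)=o(n)\qquad\text{for }b\ge L^2 .
\end{equation}

Call $y\in U$ \emph{typical} if, with probability at least $7/8$, a probe from $y$ satisfies the first two inequalities of \eqref{eq-regular} and also $\|p_z^{\ell_3}-p_y^\ell\|_1\le1/10$. For each of these three requirements, the failure probabilities sum to $o(n)$ over $y\in U$. For the first, this is \eqref{eq-light}. For the second, use
\[
\eta(p_x^{\ell_2})\le\eta(p_y^{\ell_1+\ell_2})+\|p_x^{\ell_2}-p_y^{\ell_1+\ell_2}\|_1,
\]
together with \eqref{eq-light} and Lemma~\ref{lem-entropy} for $(t,b)=(\ell_1,\ell_2)$. For the third, use Lemma~\ref{lem-entropy} for $(t,b)=(\ell_1+\ell_2,\ell_3)$. So all but $o(n)$ vertices of $U$ are typical.

Let $U_0$ be the set of $v\in U$ such that every $y\in B(v)$ is typical and satisfies $\|p_y^\ell-p_v^\ell\|_1\le1/10$. Only $o(n)$ edges $uu'$ have $\|p_u^\ell-p_{u'}^\ell\|_1>1/(10r)$, and balls have constant size. Hence $|U\setminus U_0|=o(n)$. Say that $v$ is \emph{near} $s$ if
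\[
v\in U_0,\qquad P^{\ell_1}(s,v)\le2/M,\qquad\|p_v^\ell-p_s^{\ell_1+\ell}\|_1\le1/10 .
\]
By \eqref{eq-light}, the symmetry of $P$, and Lemma~\ref{lem-entropy},
\begin{equation}\label{eq-near}
\sum_s\ \sum_{v\in U\text{ not near }s}P^{\ell_1}(s,v)=o(n).
\end{equation}

For $\theta\in(0,1]$, let $\Lambda_{s,\theta}=\{v:P^{\ell_1}(s,v)\ge\theta\}$, and let $D_{s,\theta}$ be the set of its vertices that are near $s$. Call $(s,\theta)$ \emph{thick} if $\theta|\Lambda_{s,\theta}|\ge L^{-2}$. Draw an infinite sequence of independent uniform pairs $(s,\theta)$, and assign each vertex $v$ to the first pair with $v\in\Lambda_{s,\theta}$. One pair covers $v$ with probability $1/n$. So the pair assigned to $v$ has density $\mathbf 1[v\in\Lambda_{s,\theta}]$ with respect to $\sum_s\int d\theta$, and two vertices $u,v$ are assigned differently with probability at most $\|p_u^{\ell_1}-p_v^{\ell_1}\|_1$.

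Delete the following vertices from $U$:
\begin{enumerate}
\item the ends of every edge whose ends are assigned differently;
\item every vertex that is not near the source of its pair;
\item every vertex whose pair is not thick;
\item every vertex whose pair $(s,\theta)$ is thick and which lies in a fixed minimum set meeting all copies in $G[D_{s,\theta}]$.
\end{enumerate}
Since $H$ is connected, no copy survives. The first two steps delete $o(n)$ vertices in expectation, by Lemma~\ref{lem-entropy} and \eqref{eq-near}. The third deletes at most $n\int_0^1\min(n,1/(\theta L^2))\,d\theta=O(n/L)$ in expectation. Therefore
\[
\sum_s\int_{\theta:\,(s,\theta)\text{ thick}}\hit(D_{s,\theta})\,d\theta\ \ge\ \eps n/2-o(n).
\]
For every $s$ we have $\int_0^1|\Lambda_{s,\theta}|\,d\theta=1$. So each $s$ contributes at most $1$ to the sum. It contributes at most $\eps/4$ unless it has a thick pair with $\hit(D_{s,\theta})\ge\eps|\Lambda_{s,\theta}|/4$. Thus at least $\eps n/5$ vertices $s$ have such a pair.

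For this pair, take $D=D_{s,\theta}$ and $q=p_s^{\ell_1+\ell}$. Then $\hit(D)\ge\eps|D|/4$. Also
\[
|D|\ge\hit(D)\ge\eps|\Lambda_{s,\theta}|/4\ge\eps/(4L^2\theta),
\]
which gives the first condition of Definition~\ref{def-well}. As $D$ is nonempty, $\theta\le2/M$, and so $|D|\ge\eps L^{18}/8\ge L^{17}$. The second condition follows by adding the three bounds of $1/10$ above.
\end{proof}

The procedure of Theorem~\ref{thm-main} combines {\sc Pattern Finder} with a local search. A similar division into a local case and a random walk case appears in~\cite{KSS18}.

\begin{center}
\fbox{\begin{minipage}{0.93\columnwidth}
{\sc Explorer}\\
{\bf Input:} Graph $G$\\[3pt]
Perform $L$ independent rounds of the following steps.
\begin{enumerate}
\item Choose a uniform vertex $s$, and query all edges at the vertices within distance $(\ln L)^2$ of $s$.
\item Run {\sc Pattern Finder} on input $s$.
\end{enumerate}
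\end{minipage}}
\end{center}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Step~1 makes $n^{o(1)}$ queries, so the total is $O(\sqrt nL^{13})$. Let $\hit_H(G)\ge\eps n$, and assume first that $H$ is connected.

Start with $U=V$. While some $Y\subseteq U$ has $|Y|\le M$ and $|N(Y)|<\alpha|Y|$, delete $N(Y)$, set $Y$ aside, and remove both from $U$. This deletes at most $\alpha n$ vertices and ends with an expanding, possibly empty, set $U$. Inside each set $Y$ that was set aside, grow a ball until its next layer has at most $\alpha$ times its size. Delete that layer, and repeat on the rest of $Y$. This deletes at most $\alpha n$ further vertices. Every remaining component outside $U$ has at most $M$ vertices and radius at most $\log_{1+\alpha}M=O(\log L)$.

If the components outside $U$ that contain a copy cover at least $\alpha n$ vertices, then Step~1 finds a copy with probability at least $\alpha$. Otherwise $\hit(U)\ge\eps n-3\alpha n\ge\eps n/2$. By Lemmas~\ref{lem-source} and~\ref{lem-well}, Step~2 then finds a copy with probability $\Omega(1)$. In both cases the copy has at most $L^{20}$ vertices. So any $\Omega(L)$ rounds find such a copy with probability $1-o(1)$.

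Now let $H$ have components $H_1,\dots,H_k$. Each satisfies $\hit_{H_i}(G)\ge\eps n$. Split the rounds evenly into $k$ groups, and use the $i$th group to find a copy of $H_i$. Since $s$ is uniform and $P$ is doubly stochastic, a group sees any fixed vertex with probability at most $n^{-1/2+o(1)}$. The groups are independent and the copies have polylogarithmic size. So the copies are disjoint with probability $1-o(1)$.

Finally, let $\mathcal H$ be a finite family of patterns. The tester runs {\sc Explorer} and rejects exactly when the queried edges contain a copy of a member of $\mathcal H$. For $n$ below a constant, it reads the whole graph. It never rejects a graph with the property. Suppose that $\hit_H(G)<\eps n/|\mathcal H|$ for all $H\in\mathcal H$. Deleting the edges at the vertices of these hitting sets removes fewer than $\eps dn$ edges and destroys all copies, because patterns have no isolated vertices. So in an $\eps$-far graph, some $H\in\mathcal H$ has $\hit_H(G)\ge\eps n/|\mathcal H|$, and the first part of the theorem applies.
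\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-main}]
Isolated vertices of a forbidden graph can be ignored. Indeed, Theorem~\ref{thm-main} finds the rest of the graph on $o(n)$ vertices, which leaves room for them.

For the first item, let $k$ be a common period of the sets $S_e$, and label $G$ by $g\equiv1$ in $\mathbb{Z}_k$. Each $S_e$ is a finite union of singletons and progressions $\{b,b+k,b+2k,\dots\}$. A singleton is expressed by a path of rigid edges. A progression is expressed by $b-1$ rigid edges followed by a flexible edge of value $1$. This gives a finite family of patterns. For the second item, use a triangle with two rigid edges and a flexible edge of value $j-2$.

An $H$-minor is given by disjoint trees, one for each vertex of $H$, and one edge between the corresponding trees for each edge of $H$. It is \emph{odd} if the trees can be properly $2$-colored so that all the connecting edges are monochromatic. We may assume that every leaf is an end of a connecting edge. The model is then a subdivision of one of finitely many graphs, with the connecting edges rigid. Whether it is odd depends only on the parities of its paths. So minors and odd minors are both described by finitely many patterns. A minor-closed property has finitely many forbidden minors~\cite{RS20}.

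An immersion-closed property has finitely many forbidden immersions~\cite{RS23}. An immersion of $H$ maps its vertices injectively into $V$ and its edges to edge-disjoint paths between the images of their ends. To express this by a pattern, define a graph $G^*$ labelled by $\mathbb{Z}_2$. It has a node for each edge of $G$, and nodes $v^0,\dots,v^d,v'$ for each vertex $v$. Join every $v^i$ to the edges at $v$, with label $0$, and join $v^0$ to $v'$, with label $1$. After padding with isolated nodes to a known size, $G^*$ has $O(n)$ nodes and bounded degree, and a query to it costs $O(1)$ queries to $G$.

Let $H^*$ consist of $H$, with flexible edges of value $0$, and a rigid pendant edge of value $1$ at every vertex. In a copy of $H^*$, the vertices of $H$ are mapped to nodes $v^0$, and the paths use disjoint sets of edge nodes. This gives an immersion of $H$ in $G$. Conversely, an immersion lifts to a copy of $H^*$, with different nodes $v^i$, $i\ge1$, for the different paths through $v$. Hence a set $X$ meeting all copies of $H^*$ yields at most $d|X|$ edges of $G$ that meet all immersions of $H$: take the edges in $X$, and all edges at any vertex that has a node in $X$. If $G$ is $\eps$-far from the property, then $\hit_{H^*}(G^*)=\Omega(n)$ for some forbidden $H$, and Theorem~\ref{thm-main} applies to $G^*$.
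\end{proof}

\begin{thebibliography}{99}

\bibitem{BDKY15} I.~Benjamini, H.~Duminil-Copin, G.~Kozma, and A.~Yadin. Disorder, entropy and harmonic functions. \emph{Annals of Probability}, 43(5), 2015.

\bibitem{BSS08} I.~Benjamini, O.~Schramm, and A.~Shapira. Every minor-closed property of sparse graphs is testable. In \emph{STOC}, 2008.

\bibitem{CGRSSS} A.~Czumaj, O.~Goldreich, D.~Ron, C.~Seshadhri, A.~Shapira, and C.~Sohler. Finding cycles and trees in sublinear time. \emph{Random Structures \& Algorithms}, 45(2), 2014.

\bibitem{FR26} Y.~Fei and R.~Rubinfeld. Testing bipartiteness in logarithmic rounds. arXiv:2606.13583, 2026.

\bibitem{FLVW} H.~Fichtenberger, R.~Levi, Y.~Vasudev, and M.~W\"otzel. A sublinear tester for outerplanarity (and other forbidden minors) with one-sided error. In \emph{ICALP}, 2018.

\bibitem{GR99} O.~Goldreich and D.~Ron. A sublinear bipartiteness tester for bounded degree graphs. \emph{Combinatorica}, 19(3), 1999.

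\bibitem{GR02} O.~Goldreich and D.~Ron. Property testing in bounded degree graphs. \emph{Algorithmica}, 32(2), 2002.

\bibitem{KV83} V.~Kaimanovich and A.~Vershik. Random walks on discrete groups: boundary and entropy. \emph{Annals of Probability}, 11(3), 1983.

\bibitem{KY13} K.~Kawarabayashi and Y.~Yoshida. Testing subdivision-freeness: property testing meets structural graph theory. In \emph{STOC}, 2013.

\bibitem{KT02} J.~Kleinberg and \'E.~Tardos. Approximation algorithms for classification problems with pairwise relationships: metric labeling and Markov random fields. \emph{Journal of the ACM}, 49(5), 2002.

\bibitem{KPS24} T.~Korhonen, Mi.~Pilipczuk, and G.~Stamoulis. Minor containment and disjoint paths in almost-linear time. In \emph{FOCS}, 2024.

\bibitem{KSS18} A.~Kumar, C.~Seshadhri, and A.~Stolman. Finding forbidden minors in sublinear time: a $n^{1/2+o(1)}$-query one-sided tester for minor closed properties on bounded degree graphs. In \emph{FOCS}, 2018. arXiv:1805.08187.

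\bibitem{RS20} N.~Robertson and P.~Seymour. Graph minors. XX. Wagner's conjecture. \emph{Journal of Combinatorial Theory B}, 92(2), 2004.

\bibitem{RS23} N.~Robertson and P.~Seymour. Graph minors XXIII. Nash-Williams' immersion conjecture. \emph{Journal of Combinatorial Theory B}, 100(2), 2010.

\bibitem{S09} C.~Seshadhri. Testing cycle-freeness: Finding a certificate. arXiv preprint, June 2009.

\bibitem{TY23} R.~Thomas and Y.~Yoo. Packing cycles in undirected group-labelled graphs. \emph{Journal of Combinatorial Theory B}, 161, 2023.

\bibitem{Y26} Y.~Yoshida. Bounded-width CSPs are testable with sublinear queries in the bounded-degree model. arXiv:2612.05371, 2026.

\end{thebibliography}

\end{document}
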